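\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\hX}{\widehat{X}}
\newcommand{\hcX}{\widehat{\mathcal X}}
\newcommand{\map}{\dashrightarrow}
\newcommand{\pic}{\operatorname{Pic}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem*{notation*}{Notation}

\numberwithin{equation}{section}

\begin{document}

\title{Global deformations of quartic hypersurfaces}
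\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all compact complex manifolds that are deformation equivalent to a smooth quartic hypersurface of dimension at least three. No K\"ahler assumption is made.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

Two compact complex manifolds are \emph{deformation equivalent} if they are joined by a finite chain of smooth proper holomorphic families with connected bases. Kodaira and Spencer showed in \cite{KS} that a small deformation of a smooth hypersurface of dimension $n\geq 3$ is again a hypersurface. To describe the whole deformation class one must also understand limits. We call $X$ a \emph{limit of hypersurfaces of degree $d$} if it is the central fiber of a proper holomorphic submersion $\pi:\cX\to\Delta$ over a disc, all of whose other fibers are smooth hypersurfaces of degree $d$ in $\p^{n+1}$.

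The basic difficulty is that a limit of projective manifolds need not be K\"ahler \cite{Hir}. The hyperplane class specializes to a big line bundle on $X$, but this line bundle could have zero or negative degree on some curves. So neither Kodaira vanishing nor the classification of Fano manifolds can be applied to $X$. In degrees $1$ and $2$ this difficulty was overcome by Siu and by Hwang.

\begin{thm}[{\cite{Siu}, \cite{Hwa}}]\label{thm_SH}
Let $X$ be the central fiber of a proper holomorphic submersion over a disc. Suppose that all the other fibers are isomorphic to $S$, where $S$ is either $\p^n$ or a smooth quadric of dimension $n\geq 3$. Then $X\cong S$.
\end{thm}

In dimension three there are also results on Moishezon manifolds homeomorphic to hypersurfaces of degree at most $3$, due to Koll\'ar \cite[5.3]{Kol} and Nakamura \cite{Nak}.

Degree $4$ is the first degree in which other limits are known to occur. Given forms $Q$ and $G$ of degrees $2$ and $4$, Mori \cite[4.3]{Mor} considered the family
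$$
Q(x)=ty,\qquad y^2=G(x)
$$
in $\p(1,\dots,1,2)$. Its general fiber is a quartic. For general $Q$ and $G$ its central fiber is a \emph{double quadric}, that is, a double cover of a smooth quadric branched along a smooth quartic section. Every double quadric arises in this way.

A K\"ahler limit of quartics is a Fano manifold of index $n-2$, and the classification of these (\cite{Muk}, \cite{Mel}) shows that it is a quartic or a double quadric. Further results on projective limits of hypersurfaces can be found in \cite{CL}, \cite{OS} and \cite{DS}. Here we solve the problem for quartics among all compact complex manifolds.

\begin{mainthm}
Let $X$ be a compact complex manifold of dimension $n\geq 3$. Then $X$ is deformation equivalent to a smooth quartic hypersurface if and only if $X$ is isomorphic to a smooth quartic in $\p^{n+1}$ or to a double quadric.
\end{mainthm}

Much of the proof works in any degree, and gives the following criterion. Suppose that $n\geq 3$, $d\geq 2$ and $d\neq n+2$. Then the hyperplane class extends to a line bundle $L$ on $\cX$. A basis of $\pi_*L$ defines a meromorphic map from $\cX$ onto a flat family of hypersurfaces $\{F_t=0\}\subset\p^{n+1}$ (see Notation~\ref{setup}). Let $\varphi:X\map\p^{n+1}$ be its restriction to $X$. A priori the image of $\varphi$ may have small dimension.

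\begin{thm}\label{thm_any_degree}
With this notation, suppose that $dF_0$ does not vanish identically on $\varphi(X)$. Then $\{F_0=0\}$ is smooth, and $\varphi$ maps $X$ isomorphically onto it.
\end{thm}

\begin{remarks}
{\bf (1)} The Main Theorem fails for $n=2$, since all K3 surfaces are deformation equivalent.

\smallskip

\noindent {\bf (2)} For $d=2$ and $d=3$ the hypothesis of Theorem~\ref{thm_any_degree} always holds (Lemma~\ref{low_degree}). So the argument also covers cubics, and reproves the quadric case of Theorem~\ref{thm_SH}. We do not obtain a classification for $d\geq 5$.

\smallskip

\noindent {\bf (3)} The use of limits of vector fields goes back to \cite{Siu} and \cite{Hwa}. A smooth quartic has no vector fields, so we work instead with translations of the ambient affine space. We embed the cone over $\cX$ in a smooth formal degeneration of that space, on which rescaled translations act with negative degree. For plane curves, ambient degenerations play a central role in \cite{DS}. Derivations of negative degree were used by Mori and Sumihiro \cite{MS} and by Wahl \cite{Wah} to characterize projective space, and Proposition~\ref{negative} below is a variant of their idea.
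\end{remarks}

Section~\ref{section_cone} collects the properties of $X$ that replace projectivity. Section~\ref{section_local} is local algebra: we define the formal ambient space and prove the obstruction on which all later contradictions rest. In Section~\ref{section_global} we show that this space is smooth and deduce Theorem~\ref{thm_any_degree}. Quartics are treated in Section~\ref{section_quartics}.

\begin{notation*}
The coordinate on $\Delta$ is $t$, and we shrink $\Delta$ when necessary. All derivations and differentials are relative to $\Delta$. We set $W=\C^{n+2}$, and $b=(b_0,\dots,b_{n+1})$ denotes a variable point of $W$. For $v\in W$, $\partial_v$ is differentiation with respect to $b$ in the direction $v$. If $q$ takes values in $W^*$, we write $q_v=q\cdot v$. Elements of a factorial ring are \emph{coprime} if no prime divides all of them.
\end{notation*}

\section{Limits of hypersurfaces and their cones}\label{section_cone}

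\begin{notation}\label{setup}
{\bf (1)} Fix $n\geq 3$ and $d\geq 2$ with $d\neq n+2$, and let $\pi:\cX\to\Delta$ exhibit $X$ as a limit of hypersurfaces of degree $d$. By the theorems of Ehresmann and Lefschetz, $X$ is simply connected and $H^2(\cX,\Z)=H^2(X,\Z)\cong\Z$. A nonzero multiple of the generator equals $c_1(K_{\cX})$, so the generator maps to zero in the vector space $H^2(\cX,\cO)$. Hence there is a line bundle $L$ on $\cX$ restricting to $\cO(1)$ for $t\neq 0$.

By semicontinuity $L|_X$ is big. Thus $X$ is Moishezon, $H^1(X,\cO)=0$, and $\pic(X)=\Z\cdot L$. It follows that $R=\bigoplus_k H^0(X,L^k)$ is factorial, and that every member of $|L|_X|$ is a prime divisor. We denote by $R'\subset R$ the subring of sections that extend to $\cX$.

\smallskip

\noindent {\bf (2)} Let $\hcX$ be the complement of the zero section in $L^{-1}$. For $Z\subset\cX$, let $\widehat Z\subset\hcX$ be its preimage. Sections of $L^k$ are functions of degree $k$ on $\hcX$. A vector field has degree $-k$ if it lowers degrees by $k$. The Euler field $E$, which generates the $\C^*$-action, has no zeros.

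\smallskip

\noindent {\bf (3)} The sheaf $\pi_*L$ is free of rank $n+2$, and a basis is a map $s:\hcX\to W$ of degree $1$. Its components remain linearly independent on $\hX$, so their common zero locus has codimension at least $2$ in $\hX$. The image of $\cX$ in $\p^{n+1}\times\Delta$ is defined by a form $F=F_t$ of degree $d$ with holomorphic coefficients and $F_0\neq 0$.
\end{notation}

\begin{lemma}\label{sections}
\begin{enumerate}
\item Three linearly independent sections of $L|_X$ satisfy no nontrivial homogeneous equation.
\item There is an open set $U\subset X$, with analytic complement of codimension at least $2$, such that $s$ has no zeros on $U$ and $L$ is big on every irreducible compact subvariety meeting $U$.
\item There is a nonzero homogeneous $f_0\in R'$ such that finitely many elements of $R'$ map $\{f_0\neq0\}\subset\hX$ isomorphically onto a quasi-affine variety, with meromorphic inverse.
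\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise they would map $X$ onto a plane curve of degree at least $2$, and a general member of the net would be reducible.

For the other statements, recall that a graded linear series of maximal order of growth defines a generically finite map (see \cite[\S3]{KK}).

(2) Choose $k$ such that $|kL|$ is bimeromorphic on $X$. It contracts only finitely many prime divisors. Let $h\in R$ define one of them. Then $\sum_{i\leq j}\dim(R/hR)_i\geq\dim R_j$ grows like $j^n$, so some multiple of $L$ does not contract this divisor. After replacing $k$ by a multiple, no divisor is contracted. Let $U$ be the locus where $s\neq0$ and the map given by $|kL|$ has discrete fibers.

(3) The dimension of $R'_k$ grows like $k^n$. So for some $k$ the sheaf $\pi_*L^k$ defines a bimeromorphic map on $\cX$ that does not contract $X$. Let $\cY$ be the normalization of its image. Then $\cX\map\cY$ is an isomorphism at a general point of $X$. Sections of multiples of the polarization of $\cY$ pull back to $\cX$ by Hartogs' theorem. Hence some $R'_j$ is bimeromorphic on $X$. Since $R'_1\neq0$, the claim follows.
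\end{proof}

\begin{say}[{{\bf Curves contracted by $s$}}]\label{curves}
Let $\Gamma$ be a compact Riemann surface. A meromorphic map $\gamma:\Gamma\map\hX$ is a holomorphic map $\Gamma\to X$ together with a nonzero meromorphic section of the pullback of $L^{-1}$. Suppose that $\gamma$ is nonconstant, that it meets $\widehat U$, and that $s\circ\gamma$ is constant.

In a local coordinate $z$ we can write $\gamma=z^{-\mu}\cdot\gamma_0$, where $\gamma_0$ is a holomorphic arc in $\hX$ and $\mu\geq0$ is the order of $s\circ\gamma_0$. The sum of these orders over $\Gamma$ is $L\cdot\Gamma>0$. So there is a point with $\mu\geq1$. We call such a point an \emph{end} of $\gamma$.

Suppose further that $d\gamma=\sum_i\vartheta_i(\gamma)\,d\beta_i$. Here the $\beta_i$ are meromorphic functions on $\Gamma$, and the $\vartheta_i$ are vector fields of degree $-k<0$, or more generally sections of degree $-k$ of an equivariant vector bundle having $T_{\hX}$ as a subbundle. Homogeneity gives
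\begin{equation}\label{eq_end}
z\gamma_0'-\mu E(\gamma_0)=z^{k\mu+1}\sum_i\beta_i'\,\vartheta_i(\gamma_0).
\end{equation}
At an end, the left side is nonzero for $z=0$. We conclude the following. \emph{If the $\vartheta_i$ are holomorphic along $\gamma_0$ and the $\beta_i$ have at most simple poles, then $k=1$ and $E$ lies in the span of the $\vartheta_i$ at $\gamma_0(0)$.}
\end{say}

\begin{prop}\label{negative}
Let $Z\subset X$ be an irreducible compact subvariety meeting $U$. Let $\vartheta\neq0$ be a holomorphic section of $T_{\hX}|_{\widehat Z}$ of degree $-k<0$ that is tangent to $\widehat Z$ and satisfies $\vartheta s=0$. Then $k=1$, and at some point $\vartheta$ is a nonzero multiple of $E$.
\end{prop}

\begin{proof}
Since $Es=s$, the variety $Z$ is not a point. As $L|_Z$ is big, the ring $\bigoplus_jH^0(Z,L^j)$ vanishes in negative degrees. So $\vartheta$ acts on it locally nilpotently, and every element of it restricts to a polynomial in the time $\lambda$ on an integral curve of $\vartheta$. This ring embeds a dense Zariski open subset of $\widehat Z$. Hence the integral curve through a general point extends to a meromorphic map $\p^1\map\widehat Z$. Now apply \ref{curves} with $\beta=\lambda$.
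\end{proof}

\section{Formal envelopes}\label{section_local}

In this section $O$ is the ring of convergent or of formal power series in $t,x_0,\dots,x_n$, with maximal ideal $\m$, and $T=\bigoplus O\,\partial_{x_i}$.

\begin{defn}\label{def_germ}
A \emph{hypersurface germ} is a quadruple $(O,s,q,u)$, where $s\in W\otimes O$, $q\in W^*\otimes O$ and $u=t^m$ with $m\geq0$, such that
\begin{itemize}
\item $q\not\equiv0 \pmod t$, and the ideal generated by the $q_v$ contains a power of $t$;
\item $uK\subset ds(T)\subset K$, where $K=\ker(q:W\otimes O\to O)$.
\end{itemize}
Then the $q_v$ are coprime in $O$, and $ds$ is injective. For $\kappa\in K$ let $\theta_\kappa\in T$ be defined by $\theta_\kappa s=u\kappa$. Consider the derivation
$$
D_\kappa=\partial_\kappa-\theta_\kappa
$$
of $O[[b]]$. The \emph{envelope} of the germ is the ring
$$
A=\big\{G\in O[[b]]\ \big|\ D_\kappa G=0\text{ for all }\kappa\in K\big\}.
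$$
We write $G=\sum G_j$ with $G_j$ homogeneous of degree $j$ in $b$, and call $G$ a \emph{lift} of $G_0$. A polynomial $G_0+\dots+G_k$ is a \emph{lift of order $k$} if $\partial_\kappa G_j=\theta_\kappa G_{j-1}$ for all $\kappa\in K$ and $1\leq j\leq k$.
\end{defn}

The ring $A$ contains the components of $S=s+ub$, it is stable under every $\partial_v$, and $A\cap tO[[b]]=tA$. Every derivation that kills $S$ is a combination of the $D_\kappa$.

\begin{lemma}\label{extension}
\begin{enumerate}
\item A form of degree $k$ over $O$ that is killed by all the $\partial_\kappa$ belongs to $O\cdot(q\cdot b)^k$.
\item Every lift of order $k-1$ extends to a lift of order $k$ whose last term $G_k$ has coefficients in $O[1/t]$.
\item Suppose in $(2)$ that $t^jG_k$ has coefficients in $O$, with $j\geq1$. Then $t^jG_k\equiv c\,(q\cdot b)^k\pmod t$, for some $c$ in the fraction field of $O/tO$. If $c\in O/tO$, then $G_k$ can be chosen so that $t^{j-1}G_k$ has coefficients in $O$.
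\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is clear over the fraction field, and the $q_v$ are coprime.

For (2), first invert a nonzero component of $q$, say $q_{n+1}$. Then $K$ has the basis $\kappa_i=e_i-(q_i/q_{n+1})e_{n+1}$, $0\leq i\leq n$. The derivations $D_i=D_{\kappa_i}$ satisfy $D_ib_j=\delta_{ij}$ for $j\leq n$. Their commutators kill $S,b_0,\dots,b_n$, and therefore vanish. If $G$ is a lift of order $k-1$, then
$$
\sum_{\alpha\in{\mathbb N}^{n+1}}\frac{(-b)^\alpha}{\alpha!}D^\alpha G
$$
is killed by every $D_i$ and is congruent to $G$ modulo $(b)^k$. So the finite $O$-linear system of equations for $G_k$ becomes solvable after inverting any component of $q$. It is therefore solvable after inverting $t$.

In (3), the reduction of $t^jG_k$ modulo $t$ is killed by all the $\partial_\kappa$, which gives the first claim. If $c$ is the class of $c'\in O$, subtract $t^{-j}c'(q\cdot b)^k$ from $G_k$.
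\end{proof}

\begin{defn}
The envelope is \emph{smooth} if it contains lifts $\tilde x_i$ of the $x_i$, and an element $\Phi\equiv q\cdot b\pmod{(b)^2}$.
\end{defn}

In that case each $f\in O$ has the lift $f(t,\tilde x)$. By Lemma~\ref{extension}(1), $A/\Phi A=O$. If $O$ is complete, the same lemma gives $A=\C[[t,\tilde x_0,\dots,\tilde x_n,\Phi]]$. Smoothness is preserved when $O$ is replaced by its completion.

\begin{cor}\label{coprime}
If the $q_v$ are coprime in $O/tO$, then the envelope is smooth.
\end{cor}

\begin{proof}
The element $c$ in Lemma~\ref{extension}(3) always lies in $O/tO$. So $x_i$ and $q\cdot b$ can be extended to all orders without poles.
\end{proof}

We now bring in the Euler field. Suppose that $E\in T$ satisfies $Es=s$, and extend it to $O[[b]]$ by $Eb=b$. Then $ES=S$, so $[E,D_\kappa]$ kills $S$. Thus $E$ preserves $A$.

\begin{prop}\label{euler}
Let $(O,s,q,t^m)$ be a hypersurface germ with $O$ complete and with smooth envelope $A$. Assume that the components of $s$ are linearly independent over $\C$ in $O/tO$, and that $Es=s$ for some $E\in T\setminus\m T$.
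\begin{enumerate}
\item If $m=0$, then $t$ and the components of $s-s(0)$ generate $\m$. Moreover $s(0)\neq0$ and $q(0)\neq0$.
\item If $m>0$, then there is no $v\in W$ with $(E-\partial_v)A\subset\m_A$.
\end{enumerate}
\end{prop}

\begin{proof}
If $m=0$, then $\partial_vS=v$. So $t$ and $S-s(0)$ are coordinates of $A$, and the $\partial_v$ span its derivations. This gives the first claim, and also shows that some $\partial_v\Phi$ is a unit, that is, $q(0)\neq 0$. Since $E\notin\m T$, we get $s(0)=(Es)(0)\neq0$.

Let $m>0$, and suppose that $D=E-\partial_v$ maps $A$ into $\m_A$. We have
$$
D(S-uv)=S-uv,
$$
so $s(0)=0$. The semisimple part of $D$ in its Jordan decomposition is a derivation, and it is diagonal in suitable coordinates $t,\xi_0,\dots,\xi_{n+1}$ of $A$ (see \cite[\S3]{Sai}). The variable $t$ has weight $0$, and the components of $S-uv$ have weight $1$.

Let $M(t)\xi$ be the part of $S-uv$ that is linear in $\xi$. Setting $\xi=0$ in the identity
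$$
u\cdot\mathrm{Id}=\frac{\partial S}{\partial\xi}\cdot\frac{\partial\xi}{\partial b}
$$
shows that $M$ is invertible over $\C((t))$. In particular no column of $M$ is zero, so every $\xi_i$ has weight $1$. Hence $S-uv=M\xi$.

Apply $E$ and set $b=0$. We get $M^{-1}s=E(\xi|_{b=0})$, which has entries in $O$. A pole of $M^{-1}$ would then give a linear relation among the components of $s$ modulo $t$. So $M^{-1}$ has no pole, and $E(\xi|_{b=0})$ has entries in $\m$. But $t$ and the $\xi_i|_{b=0}$ generate $\m$, so $E\in\m T$. This is a contradiction.
\end{proof}

\section{The envelope of a family of hypersurfaces}\label{section_global}

We return to Notation~\ref{setup}.

\begin{notation}\label{radius}
Write $dF(s)=t^aq$, where $q:\hcX\to W^*$ has degree $d-1$ and is not identically zero on $\hX$. Let $K=\ker q$. For $t\neq0$, $q$ has no zeros and $ds$ identifies $T_{\hcX/\Delta}$ with $K$. Let $m'\geq0$ be the least integer with $t^{m'}K\subset ds(T_{\hcX/\Delta})$. This inclusion can be tested at a general point of $\hX$, because it says that certain vector fields have no pole along $\hX$.

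Expand $F(s+b)=\sum_{j=1}^dF_j(s;b)$ by degree in $b$. Let $a_j$ be the order of vanishing of $F_j(s;\cdot)$ along $\hX$, and set
$$
m=\max\Big\{m',\ \frac{a-a_j}{j-1}\ \ (2\leq j\leq d)\Big\}.
$$
After a base change we may assume that $m$ is an integer. Put $u=t^m$ and
$$
\Phi=\frac{F(s+ub)}{t^au}=\sum_{j=1}^d\Phi_j,\qquad \Phi_j=t^{-a}u^{j-1}F_j(s;b).
$$
Then $\Phi$ is holomorphic and $\Phi_1=q\cdot b$. If $m>m'$, then some $\Phi_j$ with $j\geq2$ is nonzero on $\hX$. If $m=0$, then $a=0$, because $a_d=0$.

At each $x\in\hX$ we obtain a hypersurface germ $(\cO_{\hcX,x},s,q,u)$, whose envelope contains $\Phi$.
\end{notation}

The function $q$ may vanish along divisors of $\hX$, as it does in Mori's example. So Corollary~\ref{coprime} does not apply, and the next result needs a global argument.

\begin{prop}\label{smooth_envelope}
The envelope is smooth at every point of $\hX$.
\end{prop}

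\begin{proof}
Assume inductively that every germ, at every point of $\hX$, has a lift of order $k-1$. We show that each such lift extends to order $k$ without poles.

By Lemma~\ref{extension}(1), a lift of $0$ of order $k-1$ is congruent modulo $(b)^k$ to $\Phi G$, where $G$ is a lift of order $k-1$. Since $D_\kappa(\Phi G)=\Phi D_\kappa G\in(b)^k$, it extends to order $k$ without poles. So the problem depends only on the germ $f$ being lifted.

Let $j\geq0$ be the least integer such that $t^jG_k$ can be chosen holomorphic for all germs at all points. Such an integer exists: it suffices to lift local coordinates, the problem is $\C^*$-equivariant, and $X$ is compact.

Suppose that $j\geq1$. Lemma~\ref{extension}(3) assigns to $f$ a meromorphic germ $c(f)$ on $\hX$, which by the above is well defined modulo holomorphic germs. Substituting lifts of coordinates into $f$, we find $c(f)=\sum_i c(x_i)\,\partial_{x_i}f$. So $c$ is a global section of the sheaf of meromorphic vector fields on $\hX$ modulo holomorphic ones. It has degree $-dk$, because $q\cdot b$ has degree $d$ when $b$ is given degree $1$. It is nonzero by minimality of $j$. Moreover $c(s)$ and $c(q_v)$ are holomorphic, because $s$ and $q_v$ have the lifts $S$ and $\partial_v\Phi$.

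Let $h_q\in R$ be the greatest common divisor of the $q_v|_{\hX}$. Since $q\cdot s=0$ and the components of $s$ are independent, $q/h_q$ is not constant. Thus $\deg h_q\leq d-2$. Let $P\in R$ define the polar divisor of $c$. It divides $h_q^k$, because $c(f)(q\cdot b)^k$ is holomorphic. Choose a prime factor $h$ of $P$, with zero divisor $H\subset X$. Then $\nu=Pc|_{\widehat H}$ is a well defined nonzero holomorphic section of $T_{\hX}|_{\widehat H}$. It kills $s$, and its degree is $\deg P-dk\leq-2k$.

We claim that $\nu(h)=0$. If $hP$ divides $h_q^k$, then $\nu(h)$ has negative degree, and it vanishes because $L|_H$ is big. Otherwise $c$ has a pole of order $ki$ along $\widehat H$, where $i\geq1$ is the order of $q$ along $\widehat H$. If $\nu(h)$ were nonzero, then $c(q)$ would have order $i-1-ki<0$ along $\widehat H$, which is false. So $\nu$ is tangent to $\widehat H$, contradicting Proposition~\ref{negative}.
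\end{proof}

\begin{say}[{{\bf The ambient tangent bundle}}]\label{ambient}
From now on $A_x$ denotes the envelope of the completed germ at $x$. The lifts of order $1$ form a sheaf of rings, locally isomorphic to $\cO_{\hcX}[\Phi]/(\Phi^2)$. Its derivations with values in $\cO_{\hX}$ form an equivariant vector bundle $\widetilde T$ of rank $n+2$ on $\hX$. The subbundle of derivations that kill $\Phi$ is $T_{\hX}$.

For $v\in W$, the formula $\theta_v(G)=\partial_vG|_{b=t=0}$ defines a holomorphic section $\theta_v$ of $\widetilde T$ of degree $-1$, with $\theta_v(\Phi)=q_v$. The resulting map $\theta:W\otimes\cO_{\hX}\to\widetilde T$ agrees on $K$ with the one in Definition~\ref{def_germ}. If $m>0$, then $\theta_v(S)=0$, and Proposition~\ref{euler}(2) says that
\begin{equation}\label{no_euler}
E(x)\notin\theta_x(W)\quad\text{for every }x\in\hX.
\end{equation}
\end{say}

Let $r$ be the generic rank of $\theta$, and let $\ell$ be the degree in $b$ of $\Phi|_{\hX}$.

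\begin{lemma}\label{lines}
Assume that $m>0$.
\begin{enumerate}
\item If $x\in\widehat U$ and $\Phi_j(x;v)=0$ for all $j$, then $\theta_v(x)=0$.
\item For general $x\in\hX$, the forms $\Phi_j(x;\cdot)$ descend to $W/\ker\theta_x$, and $s(x)\in\ker\theta_x$.
\item We have $1\leq r\leq\ell$ and $\ell\geq2$. Moreover $r=1$ if and only if $m>m'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $I\subset\cO_{\hX}$ be the ideal generated by the functions $\Phi_j(\cdot\,;v)$. Locally set $\vartheta=\sum\theta_v(\tilde x_i)\partial_{x_i}$. For any lift $G$ we have $\theta_vG\equiv\vartheta G_0\pmod{q_v}$. Taking $G=\partial_v^j\Phi$ shows that $\vartheta I\subset I$. So $\vartheta$ is tangent to every irreducible component of the zero set of $I$, and it equals $\theta_v$ there. If $\theta_v(x)\neq0$, then Proposition~\ref{negative}, applied to a component through $x$, contradicts \eqref{no_euler}.

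(2) Near a general point, every section of $\ker\theta$ is the restriction of a section $\kappa$ of $K$. Then $\partial_\kappa\Phi=\theta_\kappa\Phi$ vanishes on $\hX$. Also $\theta_s=uE$ vanishes on $\hX$.

(3) Since $\theta_v(\Phi)=q_v$, we have $r\geq 1$. By (1) and (2), the forms $\Phi_1,\dots,\Phi_\ell$ have no common nontrivial zero in a space of dimension $r$. So $r\leq\ell$. Next, $r=1$ if and only if every $\theta_\kappa$ is divisible by $t$, which means that $m>m'$. Finally, $\ell=1$ would force $r=1$, hence $m>m'$, hence $\ell\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_any_degree}]
The hypothesis says that $a=0$. If $m>0$, then $\Phi_j|_{\hX}=0$ for $j\geq2$, contrary to Lemma~\ref{lines}(3). So $m=0$. By Proposition~\ref{euler}(1), $s:\hX\to W\setminus\{0\}$ is an immersion, and $dF_0$ has no zeros on its image. Hence $\varphi$ is a local isomorphism into the smooth locus of $\{F_0=0\}$. Its image is open and closed, so this hypersurface is smooth. It is also simply connected, so $\varphi$ is an isomorphism.
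\end{proof}

In particular, $m=0$ if and only if $a=0$. We shall also need to know that lifts are algebraic along the hypersurface $\cH=\{\Phi=0\}\subset\hcX\times W$.

\begin{lemma}\label{sharp}
Let $f\in H^0(\cX,L^k)$. There is a meromorphic function $f^\sharp$ of degree $k$ on the closure of $\cH$ in $\hcX\times\p(W\oplus\C)$ with the following properties. It is holomorphic on $\cH\setminus\{t=0\}$. It is also holomorphic at $(x,0)$ for each $x\in\hX$, and its Taylor series there is the class of any lift of $f$ in $A_x$.
\end{lemma}

\begin{proof}
Smooth hypersurfaces are projectively normal, so $t^Nf=P(s)$ for some $N$ and some form $P$ with coefficients in $\cO_\Delta$. Set $f^\sharp=t^{-N}P(s+ub)$. If $\tilde f\in A_x$ lifts $f$, then $P(S)-t^N\tilde f\in\Phi A_x$. So $P(S)$ is divisible by $t^N$ in the completion of $\cO_{\cH,(x,0)}$, and hence in that ring itself.
\end{proof}

\section{Quartics}\label{section_quartics}

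We first determine the shape of $\Phi$ when Theorem~\ref{thm_any_degree} does not apply.

\begin{lemma}\label{low_degree}
Suppose that $d\leq4$ and $m>0$. Then $d=4$, and on $\hX$ we have
$$
\Phi=q\cdot b+(g\cdot b)^2,
$$
where the $g_v$ are linear combinations of the components of $s$ and are coprime in $R$.
\end{lemma}

\begin{proof}
If $\ell=d$, then $\Phi_d$ is a nonzero multiple of $F_0(b)$. By Lemma~\ref{lines}(2) it is invariant under translation by the vectors $s(x)$, which span $W$. This is absurd.

Next, comparing coefficients in $F(s(x)+\lambda s(x'))$ gives
\begin{equation}\label{symmetry}
F_j\big(s(x);s(x')\big)=F_{d-j}\big(s(x');s(x)\big).
\end{equation}
Suppose that $\ell=d-1\geq2$. By \eqref{symmetry}, $\Phi_\ell(x;s(x'))=u^{d-2}\,q(x')\cdot s(x)$, and this vanishes on $\hX\times\hX$. For fixed general $x$ we obtain a nontrivial homogeneous equation among $r\leq3$ independent sections of $L$. This contradicts Lemma~\ref{sections}(1). Hence $d=4$, $\ell=2$ and $r\leq2$.

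Suppose that $\Phi_2(x;\cdot)$ has rank $2$ for general $x$. In a plane complementary to $\ker\theta_x$, the equation $\Phi(x;b)=0$ defines a conic. It passes through $0$, and by Lemma~\ref{lines}(1) it contains no line through $0$. So its projective closure $\Gamma$ is smooth. It has two points at infinity, so $b$ has simple poles on $\Gamma$.

For $b\in\Gamma$ near $0$, the lifts $\tilde x_i(x,b)$ define a formal arc $\gamma$ in $\hX$. Since $A_x/\Phi A_x=\widehat\cO_{\hcX,x}$, we have $G(x,b)=G_0(\gamma(b))$ for every $G\in A_x$. It follows that $s\circ\gamma$ is constant and that $d\gamma=\sum\theta_{e_i}(\gamma)\,db_i$. By Lemma~\ref{sharp}, every element of $R'$ restricts along $\gamma$ to a rational function on $\Gamma$. So $\gamma$ extends to a meromorphic map $\Gamma\map\hX$, by Lemma~\ref{sections}(3). Now \ref{curves} contradicts \eqref{no_euler}.

Thus $\Phi_2$ has rank $1$. As $R$ is factorial, $\Phi_2=h\,(g\cdot b)^2$ with the $g_v$ coprime. Since $g\cdot s=0$, $g$ has positive degree. The coefficients of $\Phi_2$ have degree $2$, so $g$ has degree $1$ and we may take $h=1$. By \eqref{symmetry} with $j=2$, we have $g(x)\cdot s(x')=\pm g(x')\cdot s(x)$. Letting $s(x')$ run through a basis of $W$ shows that $g$ is linear in $s$.
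\end{proof}

Until the proof of the Main Theorem we assume that $d=4$ and $m>0$.

\begin{lemma}\label{rank_one}
We have $r=1$. Consequently $m>m'$, and $q=2yg$ on $\hX$ for some nonzero $y\in R_2$.
\end{lemma}

\begin{proof}
Suppose that $r=2$. By Lemma~\ref{lines}(1), $g\wedge q\neq0$. The sections $g_w\theta_v-g_v\theta_w$ of $\widetilde T$ generically span the line $\theta(\ker g)$. Since $\pic(X)=\Z\cdot L$, we can write
$$
g_w\theta_v-g_v\theta_w=p_{vw}\,\zeta,
$$
where $p_{vw}\in R_j$, and $\zeta$ is a section of $\widetilde T$ of degree $-j$ that vanishes along no divisor. Set $h=\zeta(\Phi)$. Then $p_{vw}h=g_wq_v-g_vq_w$, so $h\neq0$.

Assume that $h$ is constant. The sections $\theta_v-q_v\zeta/h$ are tangent to $\hX$, and at a general point $x$ they vanish for $v\in\ker g(x)$. So they equal $g_v\alpha$, where $\alpha$ is a holomorphic vector field of degree $-2$ that kills $s$. It is nonzero because $r=2$. This contradicts Proposition~\ref{negative}.

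So $h$ has a prime factor $h_1$, with zero divisor $H$. Suppose that $h_1$ does not divide $p_{vw}$ for some $v,w$. At a general point $x\in\widehat H$, the vector $v'=g_w(x)v-g_v(x)w$ satisfies $g_{v'}(x)=q_{v'}(x)=0$ and $\theta_{v'}(x)\neq0$. This contradicts Lemma~\ref{lines}(1).

Hence $h_1$ divides the $2$-form $p$. The quotient is not constant, because $p(s,\cdot)=0$. So $j>\deg h_1\geq1$. Along $\widehat H$ the section $\zeta$ is tangent to $\hX$, and $\zeta(h_1)$ has negative degree. Therefore $\zeta$ is tangent to $\widehat H$. It kills $s$ and has degree $-j\leq-2$, which again contradicts Proposition~\ref{negative}.

The remaining statements follow from Lemma~\ref{lines}.
\end{proof}

\begin{say}[{{\bf Even functions}}]\label{even}
Fix $x\in\hX$. Set $\bar A=A_x/tA_x\subset\widehat\cO_{\hX,x}[[b]]$ and $\beta=g\cdot b$, so that $\Phi=2y\beta+\beta^2$ in $\bar A$. The ring $\bar A$ contains $s$, and hence the $g_v$. These are coprime in $\bar A$, as one sees by setting $b=0$.

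Since $m>m'$, we have $g_w\partial_v=g_v\partial_w$ on $\bar A$. So there is a derivation $\partial$ of $\bar A$ with $\partial_v=g_v\partial$ for all $v$. Put
$$
B_x=\ker\partial,\qquad \eta=\tfrac12\partial\Phi=y+\beta\in\bar A.
$$
The elements of $B_x$ do not depend on $b$, so $B_x$ is a subring of $\widehat\cO_{\hX,x}$. It is stable under $E$, and it contains $s$ and $y^2=\eta^2-\Phi$.

If $y(x)\neq0$, then $\partial\Phi$ is a unit. Hence $\bar A=B_x[[\Phi]]$ and $B_x=\widehat\cO_{\hX,x}$. If $y(x)=0$, then $\partial\eta=1$ gives $\bar A=B_x[[\eta]]$, and so
$$
\widehat\cO_{\hX,x}=B_x\oplus B_x\,y.
$$
In this case we denote by $\iota_x$ the involution that fixes $B_x$ and sends $y$ to $-y$. We say that $f\in R$ is \emph{even} if $f\in B_x$ for all $x$.
\end{say}

Thus $\hX$ is formally a double cover along $\{y=0\}$. The next lemma provides the local quotients with envelopes of their own. For $v,w\in W$, define a meromorphic vector field of degree $0$ on $\hX$ by
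$$
\xi_{vw}=\frac{1}{2y}\,\big(t^{m'-m}\theta_{q_wv-q_vw}\big)\big|_{\hX}.
$$

\begin{lemma}\label{second}
For each $x\in\hX$ there is a hypersurface germ $(O',s',g',t^{m'})$ satisfying the hypotheses of Proposition~\ref{euler}, such that $O'/tO'=B_x$, and such that $s'$, $g'$ and its Euler field reduce to $s$, $g$ and $E$. The derivation of $O'$ associated to $g'_wv-g'_vw$ reduces to $\xi_{vw}|_{B_x}$.
\end{lemma}

\begin{proof}
The $g_v$ are coprime in $B_x$, so the envelope of any such germ is smooth by Corollary~\ref{coprime}. If $y(x)\neq0$, take $O'=\widehat\cO_{\hcX,x}$, $s'=s$ and $g'=q/2y$, for any extension of $y$.

Suppose that $y(x)=0$. Since $E$ does not vanish at the closed point, $E-2$ is surjective on $A_x$. So $\eta$ is the class of some $\eta'\in A_x$ with $E\eta'=2\eta'$. Let $O'=A_x/\eta'A_x$, and let $s'$ and $g'_v$ be the images of $S$ and $\partial_v\eta'$. Then $O'$ is a power series ring with $O'/tO'=B_x$. The field $E$ acts on it and does not vanish at the closed point.

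After inverting $t$, the $\partial_{e_i}$ form the basis dual to the $dS_i/u$. So
$$
u\,d\eta'=\sum_i\partial_{e_i}\eta'\cdot dS_i.
$$
Hence $g'\cdot ds'=0$, and the ideal of $g'$ contains $u$.

For $G\in A_x$ and $\kappa\in K$, the element $\partial_\kappa G=\theta_\kappa G$ is divisible by $t^{m-m'}$. So modulo $t^{m-m'}$ the differential of $G$ in $b$ is proportional to $q$. It follows that
$$
\{G,G'\}=t^{m'-m}\big(\partial_vG\,\partial_wG'-\partial_wG\,\partial_vG'\big)
$$
lies in $A_x$ for all $G,G'\in A_x$. The derivation $\{\cdot,\eta'\}$ descends to $O'$, and sends $s'$ to $t^{m'}(g'_wv-g'_vw)$. The vectors $g'_wv-g'_vw$ generate $\ker g'$ after inverting any component of $g'$, and these components are coprime. Therefore $t^{m'}\ker g'$ lies in the image of $ds'$, and we have a hypersurface germ.

For the last statement we compute in $\bar A$. By linearity we may assume that $g_v\neq0$. The cyclic sum of $\partial_vG_1\cdot\{G_2,G_3\}$ vanishes. Taking $G_1=\eta$ gives $\{B_x,B_x\}=0$. Each $\partial_e$ is a derivation of the bracket, so for $f\in B_x$ we get $\partial_e\{f,\eta\}=\{f,g_e\}=0$. Thus $\{f,\eta\}\in B_x$. Finally $\{f,\Phi\}=2\eta\{f,\eta\}$, and setting $b=0$ gives $2y\,\xi_{vw}f=2y\{f,\eta\}$.
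\end{proof}

We also need the local involutions to be compatible with global sections.

\begin{lemma}\label{decomposition}
Every homogeneous $f\in R'$ can be written as $f=f_++yf_-$ with $f_+$ and $f_-$ even.
\end{lemma}

\begin{proof}
The central fiber of $\cH$ is reduced, with the two irreducible components $\{\beta=0\}$ and $\cH'=\{\beta=-2y\}$. The other fibers are normal. So the hypersurface $\cH$ is normal. Both components meet $\hX\times\{0\}$, so the function $f^\sharp$ of Lemma~\ref{sharp} is holomorphic on all of $\cH$.

Let $y(x)=0$, and write $f=f_++yf_-$ with $f_\pm\in B_x$. Then $f_++\eta f_-$ lifts $f$ to $\bar A$. Since $\eta=-y$ on $\cH'$, the Taylor series of $f^\sharp|_{\cH'}$ at $(x,0)$ is $\iota_xf$. By analytic continuation, $f^\sharp|_{\cH'}$ is killed by the vector fields $g_w\partial_v-g_v\partial_w$. So it descends to a holomorphic function on $\{g\neq0\}\subset\hX$. By Hartogs' theorem this function is an element $f^*\in R$.

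For each $x$ with $y(x)=0$, the map $\widehat\cO_{\hX,x}\to\widehat\cO_{\cH',(x,0)}$ is injective. Indeed, suppose that $h/(2y+\beta)$ is a power series in $b$. Since the $g_v$ are coprime, $h$ is then divisible by every power of $y$. We conclude that the Taylor series of $f^*$ at each such $x$ is $\iota_xf$. So $(f+f^*)/2$ and $(f-f^*)/2y$ are even elements of $R$.
\end{proof}

\begin{prop}\label{m_prime}
We have $m'=0$.
\end{prop}

\begin{proof}
Suppose that $m'>0$. For $x\in\hX$, let $A'_x$ be the envelope of the germ in Lemma~\ref{second}, with coordinates $t,\tilde x'_i,\Phi'$. For $v\in W$ define a derivation of $B_x$ by
$$
\Theta_v=\sum_i\big(\partial_v\tilde x'_i\big)\big|_{b=t=0}\,\partial_{x'_i}.
$$
Then $\xi_{vw}=g_w\Theta_v-g_v\Theta_w$ on $B_x$. The chain rule, applied to the lift $s'+t^{m'}b$, shows that $\Theta_vs\equiv0\pmod{g_v}$. Also $\xi_{vw}$ kills $s$, and hence $g$.

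Fix a general point $x_0\in\hX$, a general vector $v\in\ker g(x_0)$, and $w$ with $g_w(x_0)\neq0$. Set $\xi=\xi_{vw}$. Then $H=\{g_v=0\}$ is a prime divisor of $X$, and $\xi(x_0)\neq0$ by minimality of $m'$. Let $\gamma(\lambda)$ be the integral curve of $\xi/g_w$ through $x_0$. The map $s$ is constant on it, so it lies in $\widehat H$.

Let $f\in R_k$ be even. Then $\xi^if$ is even too, and in each $B_x$ we have
$$
\xi^if\equiv g_w^i\,\Theta_v^if\pmod{g_v}.
$$
So $\xi^if/g_w^i$ is a holomorphic function of degree $k-i$ on $\widehat H$. It vanishes for $i>k$, and hence $f\circ\gamma$ is a polynomial in $\lambda$. This applies in particular to $y^2$.

Let $\Gamma$ be the compact Riemann surface with function field $\C(\lambda,y\circ\gamma)$. It has degree at most $2$ over the $\lambda$-line. By Lemmas~\ref{decomposition} and \ref{sections}(3), $\gamma$ extends to a meromorphic map $\Gamma\map\hX$. Choose an end, write $\gamma=z^{-\mu}\cdot\gamma_0$ there, and let $x=\gamma_0(0)$.

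We claim that $\lambda$ has a pole of order at most $\mu$ at this end. If not, then $\mu=1$ and we can take $\lambda=z^{-2}$. The covering involution of $\Gamma$ is then $z\mapsto-z$, and it changes the sign of $y\circ\gamma$. So $y\circ\gamma_0=z^2\,(y\circ\gamma)$ is odd, and $y(x)=0$. Consider the arc
$$
\gamma_1(z)=z\cdot\gamma(-z)=(-1)\cdot\gamma_0(-z).
$$
By Lemma~\ref{decomposition}, every element of $R'$ has the same restriction to $\gamma_1$ and to the formal arc $\iota_x\circ\gamma_0$. By Lemma~\ref{sections}(3), the locus of pairs of points not separated by $R'$ is the union of the diagonal and a subset of $\{f_0=0\}$. As $f_0\circ\gamma_1\neq0$, the two arcs coincide. But their centers are $(-1)\cdot x$ and $x$, which are different. This proves the claim.

The field $\xi/g_w$ has degree $-1$, and along $\gamma_0$ it acts on $B_x$ as $\Theta_v$. So \eqref{eq_end} gives, for all $f\in B_x$,
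$$
z\,(f\circ\gamma_0)'-\mu\,(Ef)\circ\gamma_0=z^{\mu+1}\lambda'\cdot(\Theta_vf)\circ\gamma_0.
$$
By the claim, $z^{\mu+1}\lambda'$ is holomorphic. Setting $z=0$, we find a constant $c$ such that $E-\Theta_{cv}$ vanishes at the closed point of $B_x$. Moreover $E\Phi'$ and $\partial_v\Phi'$ lie in the maximal ideal of $A'_x$, the latter because $g_v(x)=0$. Hence $E-\partial_{cv}$ maps $A'_x$ into its maximal ideal. This contradicts Proposition~\ref{euler}(2).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Double quadrics are limits of quartics by Mori's construction, so only the direct implication needs proof.

First let $X$ be a limit of quartics. If $m=0$, then $a=0$, and $X$ is a quartic by Theorem~\ref{thm_any_degree}.

Suppose that $m>0$. By Proposition~\ref{m_prime}, we can apply Proposition~\ref{euler}(1) to the germs of Lemma~\ref{second}. So for every $x\in\hX$ we have $s(x)\neq0$, and the components of $s-s(x)$ generate the maximal ideal of $B_x$. Since $\widehat\cO_{\hX,x}$ is finite over $B_x$, the map $\varphi$ is a finite morphism onto a hypersurface $Q$, which is not a hyperplane. As $a>0$, the quartic $F_0$ is singular along $Q$. Therefore $Q$ is a quadric.

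The affine cone over $Q$ is normal, so its completed local ring at $s(x)$ is a domain of dimension $n+1$. This ring surjects onto the regular ring $B_x$ of the same dimension, so the two are isomorphic. Hence $Q$ is smooth. Since $L^n=4$, the morphism $\varphi:X\to Q$ has degree $2$. By \ref{even} its ramification divisor is $\{y=0\}\in|2L|$. So $X$ is a double quadric.

It remains to show that being a limit of quartics is an open and closed condition in smooth proper families. We use the following observation. If one fiber of a family over a disc is a quartic, then so are all fibers outside a discrete set. Indeed, the nearby fibers are quartics by \cite{KS}. So, as in Notation~\ref{setup}, we obtain $L$ and a bimeromorphic map onto a family of quartic hypersurfaces. By the proper mapping theorem, the locus over which this map is not an isomorphism onto a smooth family is a proper analytic subset of the disc.

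For openness, note that a limit of quartics is Fano by the first part of the proof. So its Kuranishi space is smooth, and we may take it to be a ball. This ball contains quartics, and the observation applies to the discs joining them to any other point.

For closedness, suppose that a fiber $X$ of a family is approached by fibers that are limits of quartics. The Kuranishi family of $X$ is complete at all points near the origin \cite{Kur}. So it contains quartics arbitrarily close to the origin. Resolve the singularities of its reduced base. Then the quartics accumulate at some point over the origin, and a disc in a coordinate ball joins this point to one of them. By the observation, $X$ is a limit of quartics.
\end{proof}

\end{document}
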